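# Hyperbolic 3-manifolds without spherical CR structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weeks manifold carries no spherical CR structure, and that infinitely many closed hyperbolic 3-manifolds have no spherical CR uniformization.

## 1. Introduction

A *spherical CR structure* on a 3-manifold $N$ is an atlas with values in the ideal boundary $\mathbb S^3$ of the complex hyperbolic plane $\mathbb H^2_{\mathbb C}$, whose transition maps come from isometries. We call $N$ *uniformizable* if $N\simeq\Omega/\Gamma$, where $\Gamma\subset\mathrm{PU}(2,1)$ is discrete, its domain of discontinuity $\Omega\subset\mathbb S^3$ is connected, and $\Gamma$ acts freely on $\Omega$.

Such structures are a main reason to study complex hyperbolic triangle groups. R. Schwartz found a closed hyperbolic 3-manifold at infinity of a triangle group [Sch2], and then infinitely many by Dehn surgery [Sch3]; see also [DeF] and [Aco]. These examples belong to the picture described in [Sch1], where triangle groups are divided into the two types studied in [Gro] and [LiP]. They raise a basic question: does every closed orientable hyperbolic 3-manifold carry a spherical CR structure?

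The answer is no. Recall that the Weeks manifold is the closed orientable hyperbolic 3-manifold of least volume.

**1.1. Theorem.** *The Weeks manifold carries no spherical CR structure, uniformizable or not.*

This follows from a fixed point property.

**1.2. Theorem.** *Every isometric action of the fundamental group of the Weeks manifold on $\mathbb H^2_{\mathbb C}$ fixes a point of $\mathbb H^2_{\mathbb C}$.*

The proof passes through the *sister* of the figure-eight knot complement, that is, the once-punctured torus bundle $Y$ whose monodromy has trace $-3$. We show that every irreducible $\mathrm{PU}(2,1)$-representation of $\pi_1Y$ comes from a group generated by three reflections. This also gives an infinite family.

**1.3. Theorem.** *There is an open cone of slopes in which the uniformizable Dehn fillings of $Y$ have density zero. In particular, infinitely many closed orientable hyperbolic 3-manifolds are not uniformizable.*

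We do not decide whether the manifolds in Theorem 1.3 carry non-uniformizable structures. All calculations are exact and can be checked by hand.

Goldman showed that torus bundles with Euclidean or Sol geometry carry no spherical CR structure [Gol1], and Miner classified the closed structures with amenable holonomy [Min]. We know of no earlier hyperbolic example for Theorem 1.1. The closest works in method are [HMP] and [FGKRT], which compute the $\mathrm{SL}(3,\mathbb C)$-characters of the figure-eight knot. The idea of imposing invariance under the monodromy on the traces of the fibre is taken from [HMP]. The link between real traces and reflections is in [Wil]. An analogue of Theorem 1.2 for actions on the circle is proved in [CaD].

## 2. Preliminaries

**2.1. Basic background.** Let $V$ be a 3-dimensional complex vector space with a hermitian form of signature $+,+,-$. The negative lines in $V$ form $\mathbb H^2_{\mathbb C}$, and the isotropic lines form $\mathbb S^3$ [Gol2]. A *reflection* is an element of order 2 in $\mathrm{SU}\,V$.

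We use three standard facts.

- A bounded subgroup of $\mathrm{SU}\,V$ fixes a point of $\mathbb H^2_{\mathbb C}$.
- A reducible subgroup preserves a line in $V$ (take orthogonal complements).
- A virtually solvable subgroup fixes a point of $\mathbb H^2_{\mathbb C}\cup\mathbb S^3$ or preserves a geodesic. So it is reducible.

**2.2. Traces.** For $M\in\mathrm{SU}\,V$ we have $\operatorname{tr}M^{-1}=\overline{\operatorname{tr}M}$. The Cayley–Hamilton theorem gives, for any $X$,
$$\operatorname{tr}(M^2X)=\operatorname{tr}M\operatorname{tr}(MX)-\overline{\operatorname{tr}M}\operatorname{tr}X+\operatorname{tr}(M^{-1}X).\tag{2.2.1}$$
Suppose that $M_1M_2M_3=1$. Taking $M=M_3$ and $X=M_1$, and permuting the indices cyclically, we see that
$$\operatorname{tr}(M_iM_{i+1}^{-1})-\operatorname{tr}M_i\,\overline{\operatorname{tr}M_{i+1}}\quad\text{does not depend on }i\bmod3.\tag{2.2.2}$$

The *eight traces* of a pair $M,N\in\mathrm{SL}(3,\mathbb C)$ are those of $M,N,MN,MN^{-1}$ and of their inverses.

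**2.2.3. Lemma** [Law]. *The eight traces determine the unordered pair $\{\operatorname{tr}[M,N],\operatorname{tr}[M,N]^{-1}\}$. Together with $\operatorname{tr}[M,N]$, they determine the traces of all words in $M,N$.* ■

Transposing $M$ and $N$ preserves the eight traces and exchanges the two commutator traces. Hence two pairs with the same eight traces have isomorphic semisimplifications, possibly after transposing one pair.

**2.3. The two groups.** Define
$$H:=\langle a,b\mid babab=ab^{-2}a\rangle,\qquad G:=\langle a,b\mid babab=ab^{-2}a,\ ababa=ba^{-2}b\rangle.$$
The group $G$ is the fundamental group of the Weeks manifold [CaD, Section 9].

The exponent sums of the two relators are $(0,5)$ and $(5,0)$, so $G$ has abelianization $(\mathbb Z/5)^2$. Since 5 is prime to 2 and 3, we can correct lifts of $a,b$ by scalars. Thus homomorphisms from $H$ or $G$ to $\mathrm{PU}\,V$ lift to $\mathrm{SU}\,V$, and those to $\mathrm{PU}(1,1)$ lift to $\mathrm{SU}(1,1)$.

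Put $x_n:=a^nba^{-n}$. The relation of $H$ reads
$$x_nx_{n+1}x_{n+2}x_{n+1}^2=1.\tag{2.3.1}$$
So $F:=\langle x_0,x_1\rangle$ is free and normal in $H$, and $H=F\rtimes\langle a\rangle$. On the homology of $F$, the element $a$ acts with determinant 1 and trace $-3$. Such matrices form one conjugacy class in $\mathrm{GL}(2,\mathbb Z)=\operatorname{Out}F$. Therefore $H=\pi_1Y$.

In $G$, put $g_1:=a$, $g_2:=a^{-1}b$, $g_3:=b^{-1}$, and $h_i:=g_{i+1}g_i^{-1}$, with indices mod 3. Then
$$g_1g_2g_3=1,\qquad g_i=h_{i-1}^2h_i^{-2}.$$
The cases $i=3$ and $i=1$ are the defining relations, and they imply the case $i=2$. Hence $g_i\mapsto g_{i+1}$ is an automorphism of $G$.

**2.3.2. Lemma.** *A complex representation of $G$ that preserves a full flag has finite image.*

**Proof.** It suffices to show that $H^1(G,\mathbb C_\chi)=0$ for every character $\chi$, since the representation is then a sum of characters. This is clear for $\chi=1$.

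Otherwise, put $\alpha:=\chi(a)$ and $\beta:=\chi(b)$; these are fifth roots of unity. By the symmetry $a\leftrightarrow b$, we may assume $\beta\ne1$. Subtracting a coboundary from a cocycle $f$, we arrange that $f(b)=0$. The first relation gives $(\beta-1)(1-\alpha\beta^2)f(a)=0$. If $\alpha=\beta^3$, the second gives $(2+2\beta^3+\beta^4)f(a)=0$. In either case $f(a)=0$. ■

## 3. Proof of Theorems 1.1 and 1.2

Two systems of polynomial equations appear below. They are solved in Lemmas 5.1 and 5.2.

Given $\rho:H\to\mathrm{SU}\,V$, we omit $\rho$ from the notation and put
$$u:=\operatorname{tr}b^{-1},\quad p:=\operatorname{tr}a,\quad q:=\operatorname{tr}(ab^{-1}),\quad z:=\operatorname{tr}(ab),\quad w:=\operatorname{tr}(ab^{-2}),\quad\gamma:=\operatorname{tr}(x_0x_1).$$

**3.1. Lemma.** *We have $\operatorname{tr}(x_0x_1^2)=\bar\gamma$ and*
$$w-z=uq-\bar up,\qquad\bar uz-uw=(1+u)p-(1+\bar u)q,\tag{3.1.1}$$
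$$z^2-2\bar z=qw-u\bar q+\bar p,\qquad w^2-2\bar w=pz-\bar u\bar p+\bar q,\tag{3.1.2}$$
$$\gamma=u(1-|p|^2)+\bar pq+\bar qz+p\bar z,\tag{3.1.3}$$
$$u(1+\gamma)=\bar u(1+\bar\gamma),\qquad\bar\gamma(1+u)=\gamma(1+\bar u),\tag{3.1.4}$$
$$p=w\gamma-\bar w\bar z+\operatorname{tr}(a^{-2}b).\tag{3.1.5}$$

**Proof.** The first equality in (3.1.1) is (2.2.1) for $M=b^{-1}$, $X=a$. The relation of $H$ gives $a^{-1}(bab)a=b^{-2}ab^{-1}$, so $\operatorname{tr}(ab^2)=\operatorname{tr}(ab^{-3})$. By (2.2.1), these traces are $\bar uz-up+q$ and $uw-\bar uq+p$. This is the second equality.

The relation also gives $(ab)^2=b^{-1}ab^{-2}a$ and $(b^{-2}a)^2=b^{-1}abab$. The right-hand sides are conjugate to $(b^{-1}a)^2b^{-1}$ and $a^2b$. Applying (2.2.1) to both sides yields (3.1.2).

By (2.2.2) for the triple $ab,\ b^{-1}a,\ a^{-2}$,
$$\gamma-z\bar q=\operatorname{tr}(a^3b^{-1})-q(p^2-2\bar p).$$
Two applications of (2.2.1) give $\operatorname{tr}(a^3b^{-1})=p(pq-\bar pu+\bar z)-\bar pq+u$. This proves (3.1.3).

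From (2.3.1) we read off
$$\operatorname{tr}(x_0x_1^2)=\operatorname{tr}(x_0^2x_1)=\bar\gamma,\qquad\operatorname{tr}(x_0x_1^3)=u.$$
Now (2.2.1) for $(M,X)=(x_1,x_0x_1)$ and for $(M,X)=(x_0x_1,x_0^{-1})$ gives (3.1.4).

Finally, take $M=b^{-2}a$ and $X=(ab)^{-1}$. Then $M^2X=b^{-1}ab$, $MX=a^{-1}bab$, and $M^{-1}X=a^{-1}ba^{-1}$. So (2.2.1) is (3.1.5). ■

**3.2. Proposition.** *If $\rho:H\to\mathrm{SU}\,V$ is irreducible, then $\rho(F)$ is irreducible and $u,\gamma\in\mathbb R$.*

**Proof.** If the normal subgroup $\rho(F)$ were reducible, it would be diagonalizable by Clifford's theorem. Then $\rho(H)$ would be solvable, hence reducible. So $\rho(F)$ is irreducible.

The group $F$ is generated by $M:=x_0x_1$ and $N:=x_1$. The traces of $M,N,MN,MN^{-1}$ are $\gamma,\bar u,\bar\gamma,\bar u$.

Suppose that $u\notin\mathbb R$. By Lemma 5.1, there are a primitive fifth root of unity $\chi$ and real numbers $\sigma,\sigma'$ such that
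$$\bar u=\chi+\chi^2\sigma,\qquad\gamma=\chi^2+\chi^4\sigma',\qquad\sigma\sigma'=\sigma+\sigma'.$$
Choose $M_0,N_0\in\mathrm{SL}(2,\mathbb C)$ with $\operatorname{tr}N_0=\sigma$ and $\operatorname{tr}M_0=\operatorname{tr}(M_0N_0)=\sigma'$. Then $\operatorname{tr}(M_0N_0^{-1})=\sigma$. The block diagonal pair
$$(\chi^4M_0)\oplus(\chi^2),\qquad(\chi^2N_0)\oplus(\chi)$$
lies in $\mathrm{SL}(3,\mathbb C)$ and has the same eight traces as $M,N$. By Lemma 2.2.3, $\rho(F)$ is reducible, a contradiction.

Thus $u\in\mathbb R$, and (3.1.4) gives $\gamma\in\mathbb R$. ■

For $\rho:G\to\mathrm{SU}\,V$, put $u_i:=\operatorname{tr}g_i$ and $z_i:=\operatorname{tr}h_i$. Notice that $(u,p,q,z,w)=(u_3,u_1,\bar u_2,z_3,z_2)$ and $\operatorname{tr}(a^{-2}b)=z_1$.

**3.3. Proposition.** *If $\rho:G\to\mathrm{SU}\,V$ is completely reducible and $u_1,u_2,u_3\in\mathbb R$, then $\rho(G)$ is bounded.*

**Proof.** By (3.1.1), (3.1.2), and the cyclic symmetry of $G$, for every $i$,
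$$\begin{gathered}z_{i-1}-z_i=u_i(u_{i-1}-u_{i+1}),\qquad(u_i^2-u_i-1)(u_{i+1}-u_{i-1})=0,\\ z_i^2-2\bar z_i=u_{i-1}z_{i-1}-u_{i-1}u_i+u_{i+1}.\end{gathered}\tag{3.3.1}$$
If all $u_i$ equal $u$, then all $z_i$ equal $z$. In that case (3.1.3) and (3.1.5) give
$$u=z\big(u+u^2-u^3+u(z+\bar z)\big)-\bar z^2+z.\tag{3.3.2}$$

By Lemma 5.2, after a cyclic shift of indices, $g_1,g_3$ have the eight traces of a pair in $\mathrm{SU}(3)$. The transposed pair also lies in $\mathrm{SU}(3)$. By Lemma 2.2.3, $\rho(G)$ is conjugate in $\mathrm{GL}(3,\mathbb C)$ to a subgroup of $\mathrm{SU}(3)$. ■

**Proof of Theorem 1.2.** The group $G$ has no subgroup of index 2. So the action is holomorphic and is given by some $\rho:G\to\mathrm{SU}\,V$.

Suppose that $\rho$ is irreducible. By Proposition 3.2 and the cyclic symmetry, all $u_i$ are real. By Proposition 3.3, $\rho(G)$ is bounded, so it fixes a point.

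Suppose that $\rho$ preserves a line $L$. By Lemma 2.3.2, we may assume that $\rho$ preserves no full flag. Then $L$ is not isotropic and $L^\perp$ is irreducible. If $L$ is negative, it is the required point.

If $L$ is positive, lift the action on the complex geodesic $\mathbb PL^\perp\cap\mathbb H^2_{\mathbb C}$ to $\rho':G\to\mathrm{SU}(L^\perp)\simeq\mathrm{SU}(1,1)$. The representation $\rho'\oplus1$ is completely reducible and has real traces. By Proposition 3.3, $\rho'(G)$ is bounded. So $G$ fixes a point of this complex geodesic. ■

**Proof of Theorem 1.1.** By Theorem 1.2, the holonomy of a spherical CR structure would fix a point of $\mathbb H^2_{\mathbb C}$. It would therefore preserve a round metric on $\mathbb S^3$. Pulling this metric back by the developing map gives the Weeks manifold a metric of curvature $+1$. This is impossible, since the manifold is closed and $G$ is infinite. ■

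## 4. Triangle groups and Dehn fillings

Let $I_1,I_2,I_3$ generate a free product of three groups of order 2. Extend this group by an element $\mu$ such that
$$\mu I_1\mu^{-1}=I_1I_2I_1,\qquad\mu I_2\mu^{-1}=I_3,\qquad\mu I_3\mu^{-1}=I_3I_1I_3.\tag{4.1}$$
Then $\mu$ commutes with $W:=I_1I_2I_3$, which is the word $W_B$ of [Gro].

The even words form the free group on $I_1I_2$ and $I_2I_3$. On its homology, $\mu$ acts with determinant 1 and trace 3, and $W$ acts as $-1$. So we can identify $F$ with the group of even words, and $H$ with $\langle F,\mu W\rangle$. Since $W^2$ is the commutator of a basis of $F$, the peripheral subgroup is
$$\langle\mu W,W^2\rangle=\{\mu^iW^j\mid i\equiv j\bmod2\}.$$

**4.2. Proposition.** *Every irreducible $\rho:H\to\mathrm{SU}\,V$ extends to $\langle I_1,I_2,I_3,\mu\rangle$, with each $I_k$ acting as a reflection. The map $\mu$ has a cyclic vector. There are $\alpha,\beta,\alpha',\beta'\in\mathbb C$ such that*
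$$\alpha+\beta=\alpha'\beta'=\operatorname{tr}\mu,\qquad\alpha\beta=\alpha'+\beta'=\operatorname{tr}\mu^{-1},\qquad W=(\mu-\beta)(\mu^{-1}-\alpha').\tag{4.2.1}$$
*In a suitable basis, the entries of $I_1,I_2,I_3,\mu$ are fixed polynomials in $\alpha,\beta,\alpha',\beta'$.*

**Proof.** By Proposition 3.2, the eight traces of a basis of $F$ are real. Inverting both elements of the basis therefore preserves these traces, and it preserves the commutator trace. By Lemma 2.2.3, the character of $\rho|_F$ is invariant under the central element $-1\in\operatorname{Out}F$.

Hence some linear map $J$ conjugates $A:=\rho(I_1I_2)$ and $B:=\rho(I_2I_3)$ to their inverses. By Schur's lemma, we can scale $J$ so that $J^2=1$ and $\det J=1$. Then $J$ multiplies the form by $\pm1$, and the signature forces $+1$.

Put $I_1:=AJ$, $I_2:=J$, $I_3:=JB$, and $\mu:=\rho(\mu W)W^{-1}$. No $I_k$ is trivial, since $\rho(F)$ is not solvable. The two sides of each equality in (4.1) are reflections that induce the same automorphism of $\rho(F)$. So they coincide.

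Write $s_k:=-I_k=1-e_k\otimes f_k$, where $f_k(e_k)=2$. By irreducibility, the $e_k$ form a basis of $V$ and the $f_k$ form a basis of its dual. Put $e:=e_2$ and $f:=f_2$. By (4.1), we can scale $e_3$ and $e_1$ so that
$$e_3=\mu e,\qquad s_3e_1=\mu e_3,\qquad f_3=f\mu^{-1},\qquad f_1s_3=f_3\mu^{-1}.$$
Define
$$\alpha:=-f_1(e),\qquad\beta:=-f_3(e_1),\qquad\alpha':=-f(e_1),\qquad\beta':=-f_1(e_3).$$
Then $e_1=\mu(\mu-\beta)e$ and $f_1=f\mu^{-1}(\mu^{-1}-\beta')$. In particular, $e$ and $f$ are cyclic.

By (4.1), $\mu e_1$ is proportional to $s_1e=e+\alpha e_1$. The factor is $\det\mu=1$. Dually, $f_1\mu^{-1}=f+\alpha'f_1$. Therefore
$$\mu(\mu-\alpha)(\mu-\beta)=1,\qquad\mu^{-1}(\mu^{-1}-\alpha')(\mu^{-1}-\beta')=1.$$
This gives the two trace equalities. Next,
$$W\mu^2e=-s_1s_2e_1=-s_1(e_1+\alpha'e)=(1-\alpha'\mu)e_1.$$
As $W$ commutes with $\mu$ and $e$ is cyclic, the formula for $W$ follows.

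Finally, $f(e)=2$, $f(\mu e)=\beta$, and $f(\mu^{-1}e)=\beta'$. So the last claim holds in the basis $\mu^{-1}e,e,\mu e$. ■

**Proof of Theorem 1.3.** Let $N$ be the filling of $Y$ along $\mu^iW^j$. By Thurston's Dehn filling theorem [Thu], after discarding finitely many slopes, $N$ is hyperbolic and the core of the filling is its unique shortest geodesic. By Mostow rigidity, each such manifold arises from a bounded number of slopes.

Suppose that $N=\Omega/\Gamma$ is uniformizable. Let $\rho:H\to\mathrm{SU}\,V$ lift the surjection $H\to\pi_1N\to\Gamma$.

*(1) The representation $\rho$ is irreducible.* If $\Gamma$ fixes a negative or isotropic line, it is elementary. Then $\Omega$ is simply connected and $\pi_1N=\Gamma$ is virtually nilpotent, which is impossible. If $\Gamma$ fixes a positive line, it commutes with the circle of rotations about a complex geodesic. This gives a nontrivial circle action on the closed hyperbolic manifold $N$, which is also impossible.

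So Proposition 4.2 applies. The extended group is discrete, since it contains $\rho(H)$ with index at most 2. Moreover, $\mu^iW^j$ is scalar.

*(2) There is a constant $K$ such that, for $|i|>K|j|$, the maps $\mu$ and $W$ have finite order and $\mu$ has distinct eigenvalues.* Let $m_1,m_2,m_3$ be the eigenvalues of $\mu$, and let $r:=\max|m_k|\ge1$. Put
$$R(X):=(X-\beta)(X^{-1}-\alpha'),\qquad w_k:=R(m_k).$$
By (4.2.1), we have $\beta,\alpha'=O(r)$, $w_k=O(r^2)$, and $w_1w_2w_3=1$. All implied constants are absolute.

If $r>1$, we may write $m_1=re^{\mathrm i\vartheta}$ and $m_3=r^{-1}e^{\mathrm i\vartheta}$. We claim that $\log|w_1/w_3|=O(\log r)$. For $r\ge2$, this follows from the bounds above. For $r\le2$, it holds because $R'$ is bounded on the segment $[m_3,m_1]$ and the $w_k$ are bounded away from 0. The equality $m_1^iw_1^j=m_3^iw_3^j$ now gives $|i|=O(|j|)$.

If $r=1$ and $\mu$ has a nontrivial Jordan block with eigenvalue $m$, then the derivative of $X^iR(X)^j$ vanishes at $m$. Thus $i=-jmR'(m)/R(m)$, and again $|i|=O(|j|)$.

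So, for large $K$, the map $\mu$ is diagonalizable with eigenvalues of modulus 1. They are distinct because $\mu$ has a cyclic vector. The eigenlines are then pairwise orthogonal and nonisotropic, and $W$ preserves them. Hence $\langle\mu,W\rangle$ is bounded and discrete, that is, finite.

*(3) The parameters lie on finitely many curves.* Let $S$ be the variety of tuples $(m_1,m_2,m_3,\alpha,\beta,\alpha',\beta')$ with $m_1m_2m_3=1$ that satisfy the two trace equalities in (4.2.1). Put $y:=\sum m_k$ and $y':=\sum m_k^{-1}$.

The variety $S$ is the fibre product of two double covers of the $(m_1,m_2)$-torus. They are branched along the reduced curves $y^2=4y'$ and $y'^2=4y$, which have no common component. So $S$ is an irreducible surface, finite over the torus.

Call a point of $S$ *admissible* if it arises from a uniformizable filling with $|i|>K|j|$. By Proposition 4.2, an admissible point determines $\Gamma$ up to conjugacy, and so it determines $N$.

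The functions $w_k$ do not vanish on $S$. Let $E\subset(\mathbb C^*)^4$ be the image of $S$ under $(m_1,m_2,w_1,w_2)$. It is an irreducible surface. By (2), admissible points map to torsion points of $E$. By Laurent's theorem [Lau], the Zariski closure of the torsion points of a subvariety of a torus is a finite union of torsion translates of subtori.

The surface $E$ is not itself such a translate. Otherwise some power $w_1^n$, $n\ne0$, would be a monomial in $m_1,m_2$. Exchanging $\alpha$ and $\beta$ would then show that $(m_1-\alpha)/(m_1-\beta)$ is constant on $S$. But this function equals 1 exactly where $\alpha=\beta$.

So, with finitely many exceptions, the admissible points lie over finitely many curves
$$s\mapsto(\varepsilon_1s^{k_1},\varepsilon_2s^{k_2},\varepsilon_3s^{k_3},\varepsilon_4s^{k_4}),$$
where the $\varepsilon_l$ are roots of unity and the integer vector $(k_l)$ is primitive.

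*(4) Admissible points accumulate only on a Zariski closed set $Z$ that contains none of them.* Let $Z\subset S$ consist of the points where $\mu$ has a repeated eigenvalue, or where $I_1,I_2,I_3,\mu$ normalize a nonzero abelian subalgebra of $\mathfrak{sl}(3,\mathbb C)$. This set is Zariski closed, because Grassmannians are complete.

An irreducible group that normalizes such a subalgebra permutes three common eigenlines, and so is virtually abelian. By 2.1 and (2), no admissible point lies in $Z$.

Suppose that distinct admissible points converge to a point $P\notin Z$. By Zassenhaus's lemma [Rag, Theorem 8.16], there is a neighbourhood $U$ of 1 in $\mathrm{SL}(3,\mathbb C)$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Finite order elements of such a subgroup are central in it.

At $P$, the eigenvalues of $\mu$ are distinct and of modulus 1. So we can choose $n\ge1$ such that $\mu^n$, and its conjugates by all words of length at most 14 in $I_1,I_2,I_3,\mu$, lie in $U$ and are close to 1. The same then holds at nearby admissible points. There $\mu^n$ has finite order, so it commutes with these conjugates. Also, $\mu^n\ne1$ at all but finitely many of these points.

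Let $X\ne0$ be a limit of the normalized logarithms of $\mu^n$. At $P$, the element $X$ commutes with its conjugates by words of length at most 14. So its conjugates by words of length at most 7 span an abelian subalgebra. Since $\dim\mathfrak{sl}(3,\mathbb C)=8$, this span is invariant. Hence $P\in Z$, a contradiction.

*(5) Counting.* The number of slopes with $K|j|<|i|\le T$ is at least a positive multiple of $T^2$ for large $T$. It remains to show that they produce only $o(T^2)$ admissible points.

Fix one of the curves in (3). The numbers $m_1^iw_1^j$ and $m_2^iw_2^j$ are cube roots of unity. The exponents $ik_1+jk_3$ and $ik_2+jk_4$ both vanish for at most one slope. For every other slope, $s$ is therefore a root of unity of order $O(T)$.

The preimage of this curve in $S$ has finitely many components. Each of them lies in $Z$ or meets $Z$ in a finite set. By (4), all but finitely many of the admissible values of $s$ lie in a finite union of arcs of arbitrarily small total length $\delta$. These arcs contain $O(\delta T^2)+O(T)$ roots of unity of order $O(T)$, and at most four points of $S$ lie over each. Letting $\delta\to0$ completes the proof. ■

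## 5. Solving the equations

**5.1. Lemma.** *Suppose that (3.1.1)–(3.1.4) hold and $u\notin\mathbb R$. Then there are a primitive fifth root of unity $\chi$ and a real number $\sigma\ne1$ such that*
$$\bar u=\chi+\chi^2\sigma,\qquad\gamma=\chi^2+\chi^4\frac{\sigma}{\sigma-1}.$$

**Proof.** Define the real numbers
$$s:=u+\bar u,\quad n:=|u|^2,\quad c:=1+s,\quad\theta:=2c^2+1-n,\quad\eta:=c^2+c-1.$$
By the second equality in (3.1.4), $\gamma=\kappa(1+u)$ with $\kappa\in\mathbb R$. The first then gives $1+\kappa c=0$. So $c\ne0$ and
$$\gamma=-(1+u)/c.\tag{5.1.1}$$

Write $p=x+uy$ and $q=x+\bar uy$ with $x,y\in\mathbb C$. By (3.1.1),
$$z=-(1+u)x-cy,\qquad w=-(1+\bar u)x-cy.$$
On substitution, (3.1.2) becomes $(c+\bar u)A+B=0$ and $(c+u)A+B=0$, where
$$A:=\bar x-c\bar y-c(x^2+xy-y^2),\qquad B:=\theta(\bar y+x^2+xy)+\eta xy.$$
Hence $A=B=0$, which gives
$$\theta\bar y=-x\big(\theta x+(\theta+\eta)y\big),\qquad\theta\bar x=-cy(\eta x+\theta y).\tag{5.1.2}$$

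Put $r:=x\bar y+\bar xy$. On substitution, (3.1.3) becomes
$$\gamma=u-(c+u)|x|^2-(nu+2cu-\bar u^2)|y|^2-(1+u+cu)r.$$
We use (5.1.1) and $\bar u^2=s^2-n-su$, and compare coefficients in the real basis $1,u$ of $\mathbb C$:
$$c|x|^2+(n-s^2)|y|^2+r-\tfrac1c=0,\tag{5.1.3}$$
$$|x|^2+(n+2c+s)|y|^2+(1+c)\big(r-\tfrac1c\big)=0.$$
Eliminating $r$ gives
$$\eta|x|^2=c(\theta-\eta)|y|^2.\tag{5.1.4}$$
Multiplying (5.1.4) by $\theta$ and using (5.1.2), we get
$$D\,xy(x+y)=0,\qquad\text{where }D:=\theta^2-\theta\eta-\eta^2.$$

We claim that $D=0$. Suppose not. There are two cases.

- Let $xy=0$. Then $x=y=0$, by (5.1.2) if $\theta\ne0$ and by (5.1.4) if $\theta=0$. This contradicts (5.1.3).
- Let $y=-x\ne0$. By (5.1.4), $c\theta=(c+1)\eta$, so $\eta\ne0$. By (5.1.2), $|x|^2=\theta^2/\eta^2=(c+1)^2/c^2$. Since $n-s^2=c^2+2c-\theta$, equality (5.1.3) reduces to $(c-1)^2|x|^2=1$. Hence $(c^2-c-1)\eta=0$, so $c^2=c+1$ and $\theta=c\eta$. This gives $D=0$, a contradiction.

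Thus $\theta=\varphi\eta$, where $\varphi^2=\varphi+1$. Write $\varphi=1+\chi+\bar\chi$ with $\chi$ a primitive fifth root of unity. For $P(X):=X^3-\bar uX^2+uX-1$, expansion gives
$$P(\chi)P(\bar\chi)=(1+\varphi)(\theta-\varphi\eta)=0.$$
Replacing $\chi$ by $\bar\chi$ if necessary, we have $P(\chi)=0$.

Put $\sigma:=\chi^3(\bar u-\chi)$. Then $\sigma-\bar\sigma=-\chi P(\chi)=0$. Also $c=\varphi(1-\sigma)$, so $\sigma\ne1$. Finally,
$$\varphi\big(\chi^2(\sigma-1)+\chi^4\sigma\big)=1+\chi^4+\chi^3\sigma=1+u,$$
and the formula for $\gamma$ follows from (5.1.1). ■

**5.2. Lemma.** *Let $u_i\in\mathbb R$ and $z_i\in\mathbb C$ satisfy (3.3.1), and also (3.3.2) if the $u_i$ are all equal. Then, after a cyclic shift of indices, there are $M,N\in\mathrm{SU}(3)$ such that $M,N,MN,MN^{-1}$ have traces $u_1,u_3,u_2,z_3$.*

**Proof.** Below, $\varphi=1+\chi+\bar\chi$ is a root of $X^2-X-1$, with $\chi$ a primitive fifth root of unity. Put $\Delta:=\operatorname{diag}(\chi,\bar\chi,1)$.

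*(1) The $u_i$ are not all equal.* By (3.3.1), after a shift, $u_2=u_3=\varphi$ and $u_1=\varphi-\epsilon$ with $\epsilon\ne0$. Then $z_1=z_3=:z$ and $z_2=z+\varphi\epsilon$. The quadratic equations for $i=3$ and $i=2$ read
$$z^2-2\bar z=\varphi z+\varphi\epsilon-1,\qquad z_2^2-2\bar z_2=(\varphi-\epsilon)z+\varphi\epsilon-1.$$
Their difference gives $\varphi^2z=2-\varphi\epsilon$, so $z$ is real. The first equation becomes $z^2-z-1=0$. Hence $(u_1,z)$ is $(3,\varphi)$ or $(1-\varphi,1-\varphi)$. Take $(M,N)=(1,\Delta)$ or $(\Delta^{-2},\Delta)$, respectively.

In the remaining cases $u_i=u$, $z_i=z$, and
$$z^2-2\bar z=uz-u^2+u.\tag{5.2.1}$$

*(2) The number $z$ is not real.* Comparing coefficients in the real basis $1,z$, we obtain from (5.2.1)
$$z+\bar z=u-2,\qquad|z|^2=u^2-3u+4.$$
The coefficient of $z$ in (3.3.2) then gives $(u-1)(u^2-u-1)=0$.

If $u=\varphi$, then $z=2\chi+\chi^3$ for one of the two choices of $\chi$. Take $M=\Delta$ and $N=\operatorname{diag}(1,\chi,\bar\chi)$.

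If $u=1$, then $z=(-1\pm\sqrt{-7})/2$. In $\mathrm{PSL}(2,\mathbb F_7)$, take
$$M=\begin{pmatrix}2&2\\4&1\end{pmatrix},\qquad N=\begin{pmatrix}3&-1\\1&0\end{pmatrix}.$$
The elements $M,N,MN$ have order 4, and $MN^{-1}$ has order 7. One of the two irreducible representations of this group in $\mathrm{SU}(3)$ gives the required traces.

*(3) The number $z$ is real.* Eliminating $z^2$ from (3.3.2) by means of (5.2.1), we get
$$(-u^3+3u^2+4u-1)\,z=u(2u^2-3u+2).$$
The coefficient of $z$ and the right-hand side have no common real zero. So $u$ determines $z$. Substitution in (5.2.1) gives
$$u(u-3)(u^3+2u^2+3u+1)(u^3-4u^2+5u-1)=0.$$
Both cubics have discriminant $-23$, so there are at most four real solutions.

Let $\xi\in(-1,0)$ be the real root of $X^3-X^2+1$. Direct substitution shows that the solutions $(u,z)$ are
$$(3,3),\qquad(0,0),\qquad(\xi+1,\ \xi^2-\xi+1),\qquad(\xi^2-1,\ -\xi).$$
For the first, take $M=N=1$. For the second, take $\operatorname{diag}(1,e^{2\pi\mathrm i/3},e^{-2\pi\mathrm i/3})$ and a cyclic permutation matrix.

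Since $\xi^2-2<\xi<2$, there are $M_0,N_0\in\mathrm{SU}(2)$ such that $M_0,N_0,M_0N_0$ all have trace $\xi$. Then $\operatorname{tr}(M_0N_0^{-1})=\xi^2-\xi$, and $(\xi^2-\xi)^2-1=-\xi$. The pair $M_0\oplus1,\ N_0\oplus1$ gives the third solution. The image of $M_0,N_0$ in $\mathrm{SO}(3)$ gives the fourth. ■
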